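\documentclass[10pt]{llncs}
\usepackage{amssymb,amsmath}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbf{E}}

\renewenvironment{proof}{\trivlist\item[]\emph{Proof}:}%
{\unskip\nobreak\hskip 1em plus 1fil\nobreak$\Box$
\parfillskip=0pt%
\endtrivlist}

\begin{document}

\title{Lower Bounds for Dynamic Range Reporting and Approximate Range Counting}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We prove cell-probe lower bounds for dynamic one-dimensional range searching on $w$-bit integers. If insertions take $t_u$ amortized time, then deciding whether an interval is empty takes
\[
t_q=\Omega\Bigl(\log\frac{\log w}{\log t_u}+\frac{\log w}{t_u}\Bigr)
\]
time. The same bound holds for range reporting and for approximate range counting. It allows randomization, two-sided error and unrestricted space. For range reporting it is tight whenever $t_u\ge \log w$. In particular, the $O(\log\log w)$ query time of Mortensen, Pagh and P\v{a}tra\c{s}cu (STOC 2005) is optimal, as they conjectured, and their $O(\log w)$ update time is within an $O(\log\log w)$ factor of the best possible for that query time. Constant query time, which is achievable for static sets, requires update time $w^{\Omega(1)}$.
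\end{abstract}

\section{Introduction}
In one-dimensional range searching we store a set of $n$ integers from a universe of size $U=2^w$ and answer questions about the elements in a query interval. An emptiness query asks whether there is such an element, a reporting query asks for all of them, and an approximate counting query asks for an estimate of their number. These queries are easier than predecessor search. For a static set, Alstrup, Brodal and Rauhe~\cite{ABR01} answer all three in constant time\footnote{For reporting queries we do not count the time spent on listing the answer.} and linear space, whereas predecessor search in near-linear space can require $\Omega(\log w)$ time~\cite{PT06,PT07}.

No dynamic data structure is known that combines constant query time with fast updates. Mortensen, Pagh and P\v{a}tra\c{s}cu~\cite{MPP05} support updates in $O(\log w)$ time and reporting queries in $O(\log\log w)$ time. More generally, for any update time $t_u\ge\log w$ their query time is $O(1+\log(\log w/\log t_u))$. Mortensen~\cite{M06phd} approximates the number of elements up to a factor $1+\eps$ with $O(1)$ query time and $O(w^{\eps})$ update time. Nekrich~\cite{N09} estimates a count $k$ up to an additive term $k^{1/c}$, deterministically and in the time needed for dynamic predecessor search.

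The authors of~\cite{MPP05} conjectured that their solution is optimal, and they supported the conjecture with a matching trade-off for the greater-than problem in the bit-probe model. To our knowledge, no super-constant cell-probe lower bound was known for the range searching problem itself. The bounds for exact counting~\cite{FS89} and for predecessor search do not apply to it. The bounds for membership queries need an extra restriction, such as deterministic hashing~\cite{D94}, succinct space~\cite{LLYZ23}, or less than one probe per update~\cite{VZ13,IP12}. Thus constant time for all operations had not been ruled out.

Our lower bounds are proved for emptiness queries and use only insertions. They carry over to reporting, and to any kind of approximate counting that distinguishes $0$ from positive counts. This includes a multiplicative error $1+\eps$ and the additive error $\eps k^{\alpha}$ of~\cite{N09}.
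\\
{\bf Query Time.} Our main result, proved in section~\ref{sec:query}, determines the optimal query time of range reporting for every $t_u\ge \log w$.
\begin{itemize}
\item Every data structure with update time $t_u$ needs $\Omega(\log(\log w/\log t_u))$ time to answer a query. Hence the $O(\log\log w)$ query time of~\cite{MPP05} cannot be improved even if updates may take $2^{\log^{1-\eps}w}$ time. Constant query time requires $t_u=w^{\Omega(1)}$, so the update time of Mortensen's approximate counting structure cannot be reduced to $w^{o(1)}$.
\end{itemize}
{\bf Update Time.} In section~\ref{sec:update} we consider data structures with faster updates.
\begin{itemize}
\item Every data structure with update time $t_u$ and query time $t_q$ satisfies $t_u\cdot t_q=\Omega(\log w)$. Hence queries in $O(\log\log w)$ time require updates in $\Omega(\log w/\log\log w)$ time, and some operation always takes $\Omega(\sqrt{\log w})$ time.
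\end{itemize}
Both bounds count only the cells that an update writes. We do not close the remaining $O(\log\log w)$ gap in the update time.
\\
{\bf Our Method.} Dynamic lower bounds can often be derived from static bounds for the same problem~\cite{M94,BF02}. Here the static problem is easy. We show instead that a dynamic data structure can be used to solve a harder static problem. Suppose that many keys start with the same string and continue at random. A query for a prefix of one of them must probe a cell whose address is tied to that key. Only $O(t_u)$ relevant cells are tied to an average key, so most stretches of the key have no influence on their addresses. A query that branches off the key in such a stretch still probes a cell tied to it. We attach labels to these cells in section~\ref{sec:label}. The labels seen by a query then reveal where a string leaves a given trie, and this solves predecessor search.

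We use the epochs of Fredman and Saks~\cite{FS89}. The idea that a fast query cannot look at all time scales comes from lower bounds for buffered dictionaries~\cite{VZ13,IP12}. The principle that an update cannot prepare for all query lengths underlies the greater-than bound of~\cite{MPP05}. The static lower bound that we reduce from is due to P\v{a}tra\c{s}cu and Thorup~\cite{PT06,PT07}.

Our results hold in the cell-probe model with $w$-bit cells, and therefore in the word RAM model. Logarithms are binary, $[m]=\{1,\ldots,m\}$, and $w$ is sufficiently large.

\section{Labeling the Cells of a Dynamic Data Structure}
\label{sec:label}
The memory consists of $w$-bit cells with $O(w)$-bit addresses, and all cells are initially zero. Operations communicate only through the memory. They have free access to a common random string, called the \emph{coins}, and the sequence of operations does not depend on the coins. A data structure has \emph{update time} $t_u\ge 2$ if any $N$ insertions into the empty set write at most $t_uN$ cells in expectation. It has \emph{query time} $t_q\ge1$ if, after any sequence of insertions, any emptiness query probes at most $t_q$ cells in expectation and is correct with probability at least $2/3$.

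We fix such a data structure for the rest of the paper and set $\delta=1/1000$. We run a constant number of independent copies, stop each copy of a query after $10t_q$ probes, and take the majority answer. Then a query makes at most $t=O(t_q)$ probes, whatever the memory contains, and it errs with probability at most $\delta$ on a legal memory state. The update time becomes at most $u=\Theta(t_u)$. We take $t$ and $u$ to be integers. We can assume that $t\le\log w$ and $u\le w$, because otherwise both of our theorems are trivial.

Let $D=\lfloor\sqrt w\rfloor$. A \emph{symbol} consists of $D$ bits. A \emph{key} is a string of $D$ symbols, padded with zeros to $w$ bits. For a string $p$ of at most $D$ symbols, the \emph{query $p$} is the emptiness query for the interval of all integers that start with $p$. The first $j$ symbols of $x$ are denoted by $x[1..j]$. A \emph{new} symbol is uniformly random and independent of everything else.

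\begin{lemma}\label{lemma:label}
Let $v_1,\ldots,v_m$ be strings of fewer than $D$ symbols, called stems, where $m\le 2^{w^{1/3}}$. The stems need not be distinct. Let $(i,s,\ell)$ be a random triple with $i\in[m]$ and $|v_i|<s\le\ell\le D$, such that $\Pr[s<j\le\ell\mid i]\le\eta$ for every position $j$. There is a random construction, independent of $(i,s,\ell)$, that produces coins, keys $x_1,\ldots,x_m$, a memory image $M^*$, and labels from $[m]$ for some of the cells, with the following properties.
\begin{itemize}
\item[(a)] Each $x_k$ starts with $v_k$. The remaining symbols of $x_1,\ldots,x_m$ and the coins are uniformly random and mutually independent.
\item[(b)] The expected number of cells that are non-zero or labeled is at most $m\cdot w^{O(t^2)}$.
\item[(c)] Let $p$ consist of $x_i[1..s]$ followed by $\ell-s$ new symbols. With probability at least $1-20\delta-8u\eta$, the query $p$ executed on $M^*$ probes a cell with label $i$.
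\end{itemize}
\end{lemma}
\begin{proof}
First we assume that $i$ is uniform in $[m]$. In this case we allow twice as many stems, and we bound the failure probability in (c) by $10\delta+4u\eta$. Let
\[
\beta=w^3,\qquad \theta=\delta/t,\qquad K=t^2/\delta^2 .
\]

\medskip\noindent\emph{The insertions.}
Consider $2\beta^K$ rounds. In each round we insert, for $k=1,\ldots,m$, a key that consists of $v_k$ followed by new symbols. A key that is already present is skipped. There are at most $2m\beta^K\le\delta 2^D$ keys in total.

We choose $\tau\in\{\beta^K+1,\ldots,2\beta^K\}$ and $e\in[K]$ uniformly and independently, and we stop after round $\tau$. Let $M$ be the memory at that moment. The \emph{age} of round $\rho\le\tau$ is $\tau-\rho$. The rounds with ages in $[\beta^{e-1},\beta^e)$ form the \emph{epoch}, and the rounds with smaller ages are \emph{recent}. Let $X=(X_1,\ldots,X_N)$ be the keys of the epoch in their order of insertion. Then $N=m(\beta^e-\beta^{e-1})\ge m\beta^e/2$.

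Let $W$ be the set of cells whose last write took place in the epoch. Let $A$ be the list of cells written in recent rounds, together with their contents in $M$. The image $M^*$ is obtained by taking the memory before the epoch and overwriting it with $A$. Thus $M^*$ and $M$ agree outside $W$.

All $2\beta^K$ rounds together write at most $2um\beta^K$ cells in expectation, and a fixed round has an age in $[0,L)$ with probability at most $L/\beta^K$. Hence, for every value of $e$,
\begin{equation}\label{eq:sizes}
\Ex|W|\le 2um\beta^e\le 4uN,\qquad \Ex|A|\le 2um\beta^{e-1}\le 4uN/\beta .
\end{equation}
We choose a uniformly random round of the epoch and let $x_1,\ldots,x_m$ be its keys. This gives (a). Let $\kappa$ be the position of $x_i$ in $X$. Given $e$, it is uniform in $[N]$ and independent of the keys.

\medskip\noindent\emph{Three similar queries.}
Let $\Omega$ consist of the coins, $\tau$, $e$, and all keys outside the epoch. The image $M^*$ is determined by $\Omega$ and $A$. We denote by $\Gamma(z)$ the set of at most $t$ cells that the query $z$ probes on $M^*$. Let $Y=X_\kappa[1..\ell]$, let $Y'$ consist of $v_i$ followed by $\ell-|v_i|$ new symbols, and let
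\[
G=(\Omega,A,\kappa,s,\ell,X_1,\ldots,X_{\kappa-1}).
\]
The list $A$ has a prefix-free encoding with $O(w)|A|+1$ bits. Given $\Omega$, the keys $X_k$ are independent. By the chain rule and (\ref{eq:sizes}), for every value of $e$,
\[
\frac1N\sum_{k=1}^N I(X_k;A,X_1,\ldots,X_{k-1}\mid\Omega)=\frac{I(X;A\mid\Omega)}{N}\le O\Bigl(\frac{uw}{\beta}\Bigr)+\frac1N=O\Bigl(\frac1w\Bigr).
\]
Pinsker's inequality shows that $(G,Y)$ and $(G,Y')$ are within total variation distance $O(w^{-1/2})\le\delta$. Replacing the symbols after position $s$ by new ones turns $Y$ into $p$ and does not change the distribution of $(G,Y')$. Therefore
\begin{equation}\label{eq:tv}
d_{TV}\bigl((G,Y),(G,Y')\bigr)\le\delta,\qquad d_{TV}\bigl((G,p),(G,Y')\bigr)\le\delta .
\end{equation}

The executions of a query on $M$ and on $M^*$ coincide until they reach a cell of $W$. Hence $\Gamma(Y')$ meets $W$ if and only if the execution of $Y'$ on $M$ probes a cell of $W$. The latter execution is independent of $e$, and each of its cells belongs to $W$ for at most one value of $e$. Thus
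\begin{equation}\label{eq:miss}
\Pr[\Gamma(Y')\cap W\ne\emptyset]\le t/K=\delta\theta .
\end{equation}
Since $Y'$ contains a new symbol, its interval is empty with probability at least $1-\delta$. So the answer to $Y'$ is ``non-empty'' with probability at most $2\delta$ on $M$, and by (\ref{eq:miss}) with probability at most $3\delta$ on $M^*$. By (\ref{eq:tv}), the answer to $Y$ on $M^*$ is ``non-empty'' with probability at most $4\delta$. But the interval of $Y$ contains $X_\kappa$, so the answer to $Y$ on $M$ is ``non-empty'' with probability at least $1-\delta$. The two answers are equal unless $\Gamma(Y)$ meets $W$. Hence
\begin{equation}\label{eq:hit}
\Pr[\Gamma(Y)\cap W=\emptyset]\le5\delta .
\end{equation}

\medskip\noindent\emph{The labels.}
We start with $\Omega$ and $A$, and we reveal the random symbols of $X_1,X_2,\ldots,X_N$ one at a time, from left to right. A cell $\alpha$ becomes \emph{marked} at the first moment when
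\[
\Pr[\alpha\in W\mid \Omega,\ A,\ \text{the symbols revealed so far}]\ge\theta .
\]
At the end $W$ is determined, so every cell of $W$ is eventually marked. If a cell becomes marked when a symbol of $X_k$ is revealed, then its label is the index of the stem used for $X_k$. Cells that are marked at the start, or never marked, have no label.

Let $\Gamma$ be a finite set of cells that is determined by $\Omega$, $A$ and by random choices that are independent of $X$ given $\Omega$. Stop the process at the first moment when a cell of $\Gamma$ is marked. At that moment this cell belongs to $W$ with conditional probability at least $\theta$. Hence
\begin{equation}\label{eq:stop}
\Pr[\text{some cell of }\Gamma\text{ is ever marked}]\le\Pr[\Gamma\cap W\neq\emptyset]/\theta .
\end{equation}
Applying (\ref{eq:stop}) to single cells shows that the expected number of marked cells is at most $\Ex|W|/\theta\le 2um\beta^K/\theta$. The expected number of non-zero cells of $M^*$ is at most $2um\beta^K$. This proves (b).

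\medskip\noindent\emph{The query $p$ finds its label.}
We bound the probabilities of three more events.
\begin{enumerate}
\item A cell of $\Gamma(Y)$ is marked before any random symbol of $X_\kappa$ is revealed. This event is determined by $(G,Y)$. By (\ref{eq:miss}) and (\ref{eq:stop}), the same event for $Y'$ has probability at most $\delta$. By (\ref{eq:tv}), its probability for $Y$ is at most $2\delta$.
\item A cell of $\Gamma(Y)\cap W$ is still unmarked after symbol $\ell$ of $X_\kappa$ is revealed. Given $(G,Y)$, the set $\Gamma(Y)$ is fixed, and each of its unmarked cells belongs to $W$ with probability less than $\theta$. The probability of this event is at most $t\theta=\delta$.
\item A cell of $W$ becomes marked at one of the symbols $s+1,\ldots,\ell$ of $X_\kappa$. Fix $\Omega$ and $X$. Each cell of $W$ is marked only once, say at symbol $j$ of $X_k$, and $\Pr[\kappa=k,\ s<j\le\ell]\le\eta/N$. By (\ref{eq:sizes}), the probability of this event is at most $4u\eta$.
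\end{enumerate}
Let $z$ be a string of length $\ell$ that starts with $v_i$. We say that $z$ is \emph{good} if, on revealing $z[1..s]$ as the beginning of $X_\kappa$, some cell of $\Gamma(z)$ becomes marked at one of the symbols $|v_i|+1,\ldots,s$. If this beginning has probability zero given $G$, then $z$ is not good. Whether $z$ is good depends only on $(G,z)$.

If $\Gamma(Y)$ meets $W$ and none of the three events occurs, then $Y$ is good. By (\ref{eq:hit}) this happens with probability at least $1-8\delta-4u\eta$. By (\ref{eq:tv}), $p$ is good with probability at least $1-10\delta-4u\eta$. Since $p[1..s]$ is the true beginning of $X_\kappa$, a good $p$ probes a cell with label $i$.

\medskip\noindent\emph{Non-uniform indices.}
In the general case we make $1+\lfloor m\Pr[i=k]\rfloor$ copies of each stem $v_k$. There are at most $2m$ copies in total. For a copy of $v_k$ we use the distribution of $(s,\ell)$ given $i=k$, and we use $s=\ell=|v_k|+1$ if $\Pr[i=k]=0$. We apply the uniform case to the copies and replace each label by the index of the original stem. For every $k$ we let $x_k$ be the key of an independently chosen uniform copy of $v_k$. Any particular copy is the one used for $x_i$ with probability at most $1/m$, which is at most twice its probability in the uniform case. Hence the failure probability at most doubles.
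\end{proof}

\section{Lower Bounds for Dynamic Range Searching}
\label{sec:query}
We start with the static problem that is used in both lower bounds. Then we show how labels can be used to solve it, and we apply Lemma~\ref{lemma:label} with two different families of stems.

A predecessor instance with parameters $(n,g,a)$ is a set $T$ of $n$ pairs $(I,y)$. The \emph{index} $I$ belongs to $[n]$, and $y=y_1\ldots y_g$ is a string of $g$ \emph{characters} with $a$ bits each. Pairs are ordered lexicographically. We always assume that $n$ is a power of two and that
\begin{equation}\label{eq:param}
g\ge2,\qquad a\ge\log^3w,\qquad n\ge2^{ga},\qquad \log n+ga\le w .
\end{equation}
The next Lemma is a form of the result of~\cite{PT06,PT07} that van Emde Boas search is optimal in near-linear space. We derive it from their theorem in Appendix A.

\begin{lemma}\label{lemma:hard}
For every constant $C$ there is a constant $c>0$ with the following property. For all parameters that satisfy (\ref{eq:param}), there is a distribution $\mu$ on pairs $(T,q)$ with $q\notin T$, such that every deterministic static data structure with $n2^{Ca}$ cells and at most $c\log g$ probes returns a wrong predecessor of $q$ in $T$ with probability greater than $1/3$.
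\end{lemma}

A \emph{node} is a pair $(I,z)$, where $z$ is a non-empty string of at most $g$ characters. It is \emph{inner} if $z$ is a prefix of $y$ for some $(I,y)\in T$. It is an \emph{exit} if it is not inner, but $(I,z')$ is inner for every non-empty proper prefix $z'$ of $z$. For $q=(I,y)\notin T$ there is exactly one $j$ such that $(I,y_1\ldots y_j)$ is an exit. We call this node the exit of $q$, and we call $j$ the \emph{level} of $q$. Queries with the same exit have the same predecessor. There are at most $(ng+n)2^a\le n2^{3a}$ exits, and at most $2^{ga}$ of them have the same index.

Let $(T,q)$ be drawn from $\mu$. A \emph{locator} for $\mu$ is a random object with two parts. The \emph{public part} contains the coins and a string of symbols $R(I,z)$ for every node. The \emph{private part} contains a string of at most $D$ symbols $P(I)$ for every index, and a memory image in which some cells have labels from $[g]$. We require the following.
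\begin{itemize}
\item[(L1)] The public part is independent of $T$. Given $T$, the whole locator is independent of $q$.
\item[(L2)] The expected number of non-zero or labeled cells is at most $n2^{C_0a}$.
\item[(L3)] For $q=(I,y)$, let
\[
p(q)=P(I)\,R(I,y_1)\,R(I,y_1y_2)\cdots R(I,y_1\ldots y_g).
\]
With probability at least $0.9$, the query $p(q)$ executed on the image probes a cell whose label is the level of $q$.
\end{itemize}
Here $C_0$ is an absolute constant that is large enough for the two constructions below. It does not depend on $\mu$. We say that $\mu$ is \emph{hard} if it satisfies Lemma~\ref{lemma:hard} with $C=C_0+4$.

\begin{lemma}\label{lemma:locator}
If a hard distribution with parameters $(n,g,a)$ has a locator, then $t=\Omega(\log g)$.
\end{lemma}
\begin{proof}
We store the strings $P(I)$ in an array. One static dictionary~\cite{FKS84} contains the non-zero and labeled cells of the image, with their contents and labels. If there are more than $10n2^{C_0a}$ such cells, we leave it empty. By (L2) this happens with probability at most $0.1$. A second dictionary contains all exits with their predecessors. Both dictionaries have linear size and constant query time, so we use at most $n2^{(C_0+4)a}$ cells.

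Given $q=(I,y)$, we read $P(I)$, compute $p(q)$, and simulate the query $p(q)$ on the image. For each of the at most $t$ labels $j$ that we see, we look up $(I,y_1\ldots y_j)$ in the dictionary of exits. This takes $O(t)$ probes and finds the predecessor with probability at least $0.8$.

By (L1), the public part is independent of $(T,q)$. We can therefore fix it to one value, known to the query algorithm, without increasing the error probability. Given $T$, the private part is still independent of $q$, so we can fix the best private part for every $T$. The resulting data structure is deterministic, and Lemma~\ref{lemma:hard} shows that $t=\Omega(\log g)$.
\end{proof}

In our first construction, consecutive characters are represented by blocks of geometrically decreasing lengths. The exact lengths are random, so the data structure cannot know where a query will branch off an inserted key.

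\begin{theorem}\label{theor:query}
Every data structure for one-dimensional range emptiness with update time $t_u$ has query time $t_q=\Omega(\log(\log w/\log t_u))$.
\end{theorem}
\begin{proof}
Let $B=400u$ and $h=\lfloor\log_B(D/2)\rfloor$. If $h<2$, there is nothing to prove. Otherwise $h=\Theta(\log w/\log t_u)$. We set $g=h$, $a=\lceil\log^3w\rceil$ and $n=2^{ha}$, and we construct a locator for a hard distribution $\mu$ with these parameters.

Let $c_1,\ldots,c_h$ be independent and uniform in $[B]$, and let $L_k=c_kB^{h-k}$. Then $L_1+\ldots+L_h\le2B^h\le D$.

\medskip\noindent\emph{The stems.}
Fix $T$. For every inner node $(I,z)$ with $|z|=k$ and all $\gamma_1,\ldots,\gamma_k\in[B]$, let $F(I,z,\gamma_1\ldots\gamma_k)$ be a block of $\gamma_kB^{h-k}$ new symbols. For every exit $(I,z)$ with $z=z_1\ldots z_j$ and all $\gamma_1,\ldots,\gamma_{j-1}\in[B]$, there is a stem with the name $(I,z,\gamma_1\ldots\gamma_{j-1})$. It is the string
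\[
F(I,z_1,\gamma_1)\,F(I,z_1z_2,\gamma_1\gamma_2)\cdots F(I,z_1\ldots z_{j-1},\gamma_1\ldots\gamma_{j-1}).
\]
The number of stems is $m\le n2^{3a}B^h\le n2^{4a}\le2^{w^{1/3}}$.

Let $q$ be drawn from $\mu$ given $T$, let $(I,z)$ be its exit, and let $j=|z|$. We define
\[
i=(I,z,c_1\ldots c_{j-1}),\qquad s=L_1+\ldots+L_j,\qquad \ell=L_1+\ldots+L_h .
\]
Given $i$, the value $s$ is uniform among $B$ positions that are $B^{h-j}$ apart. Moreover $\ell-s<2B^{h-j}$. A fixed position can therefore belong to $(s,\ell]$ for at most two values of $c_j$. Conditionally on $T$ and $F$, we apply Lemma~\ref{lemma:label} with $\eta=2/B$.

\medskip\noindent\emph{The locator.}
We take the coins and the image from Lemma~\ref{lemma:label}, and we replace every label $(I,z,\ldots)$ by $|z|$. All strings $P(I)$ are empty. For a node $(I,z)$ with $|z|=k$, the string $R(I,z)$ has $L_k$ symbols and is defined as follows.
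\begin{itemize}
\item If the node is inner, then $R(I,z)=F(I,z,c_1\ldots c_k)$.
\item If the node is an exit, then $R(I,z)$ consists of the $L_k$ symbols that follow the stem in the key $x_{(I,z,c_1\ldots c_{k-1})}$.
\item Otherwise $R(I,z)$ consists of new symbols.
\end{itemize}
Fix $T$ and $c_1,\ldots,c_h$. By Lemma~\ref{lemma:label}(a), all symbols of $R$ are uniform and independent of each other and of the coins. Hence the distribution of the public part does not depend on $T$. The construction uses the distribution of $q$ given $T$, but not $q$ itself. This gives (L1). By Lemma~\ref{lemma:label}(b) and $t\le\log w$, the expected number of non-zero or labeled cells is at most $n2^{4a}w^{O(t^2)}=n2^{O(a)}$. This gives (L2).

If $q=(I,y)$ has level $j$, then the nodes $(I,y_1\ldots y_k)$ with $k>j$ are neither inner nodes nor exits. Hence $p(q)$ consists of $x_i[1..s]$ followed by $\ell-s$ new symbols. By Lemma~\ref{lemma:label}(c), it probes a cell with label $j$ with probability at least $1-20\delta-16u/B=0.94$. This gives (L3), and Lemma~\ref{lemma:locator} shows that $t=\Omega(\log h)$.
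\end{proof}

\subsection{Data Structures with Fast Updates}
\label{sec:update}
If $t_u$ is small, we can use a longer predecessor instance. We encode $h=\Theta(t_u)$ instances in the length of a stem, one in each of its digits in base $B=w^{\Theta(1/h)}$. An insertion cannot serve all $h$ digits, so for some digit the queries must solve the corresponding instance. Earlier instances have much longer characters than later ones, and later instances have more indices. With this choice the total space is near-linear, in the sense of (L2), for each of the instances.

\begin{theorem}\label{theor:update}
Every data structure for one-dimensional range emptiness with update time $t_u$ and query time $t_q$ satisfies $t_u\cdot t_q=\Omega(\log w)$.
\end{theorem}
\begin{proof}
Let $h=200u$ and $B=\lfloor w^{1/(4h)}\rfloor$. If $B<2$, then $t_u=\Omega(\log w)$ and we are done. Otherwise $\log B=\Omega(\log w/t_u)$, and it suffices to show that $t=\Omega(\log B)$. We set
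\[
a_r=\lceil\log^3w\rceil B^{h-r},\qquad n_1=2^{Ba_1},\qquad n_{r+1}=n_r2^{5a_r}.
\]
For every $r\in[h]$ we have $Ba_r\le\log n_r\le Ba_1+10a_1$, and $Ba_1=O(w^{1/4}\log^3w)$. Thus the parameters $(n_r,B,a_r)$ satisfy (\ref{eq:param}). Let $\mu_r$ be a hard distribution for them. We draw the sets $T_1,\ldots,T_h$ independently, $T_r$ from $\mu_r$, and we condition on these sets.

\medskip\noindent\emph{Paths.}
Two finite distributions with $k$ and $k'$ possible values have a coupling with fewer than $k+k'$ possible pairs. To obtain it, we cut $[0,1]$ into intervals according to each distribution and draw one uniform point.

We define random \emph{paths} $\pi_0,\ldots,\pi_h$. The path $\pi_0$ is empty. Once $\pi_{r-1}$ is defined, we use the above coupling to couple it with the index $I_r$ of a query drawn from $\mu_r$ given $T_r$. Then we draw the rest of this query given $T_r$ and $I_r$, independently of $\pi_{r-1}$. Let $(I_r,z_r)$ be its exit and let $\pi_r=(\pi_{r-1},I_r,z_r)$.

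Let $m_r$ be the number of possible values of $\pi_r$. Every possible index $I_r$ occurs in at least one pair of the coupling, and there are fewer than $m_{r-1}$ further pairs. Hence
\[
m_r\le n_r2^{3a_r}+m_{r-1}2^{Ba_r}.
\]
Since $m_0=1$ and $Ba_{r+1}=a_r$, induction gives $m_{r-1}2^{Ba_r}\le n_r$ and $m_r\le n_r2^{4a_r}$. It follows that, for every $r\in[h]$,
\begin{equation}\label{eq:paths}
m_h\le n_r2^{5(a_r+\ldots+a_h)}\le n_r2^{10a_r}.
\end{equation}
In particular $m_h\le2^{w^{1/3}}$.

\medskip\noindent\emph{The stems.}
For every $r$, every possible pair $(\pi_{r-1},I_r)$ and every inner node $(I_r,z)$ of $T_r$, let $F(\pi_{r-1},I_r,z)$ be a block of $B^{h-r}$ new symbols. The \emph{string} of a path $\pi_r$ is the string of $\pi_{r-1}$, followed by the blocks $F(\pi_{r-1},I_r,z)$ for all non-empty proper prefixes $z$ of $z_r$, in order of increasing length. The string of $\pi_0$ is empty.

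There is one stem for every possible value of $\pi_h$, namely its string. The length of this stem has the digits $|z_1|-1,\ldots,|z_h|-1$ in base $B$. For $0\le r\le h$, let $s_r$ be the smallest multiple of $B^{h-r}$ that exceeds this length. Then
\[
s_h\le s_{h-1}\le\ldots\le s_0=B^h\le D,
\]
so the intervals $(s_r,s_{r-1}]$ are disjoint. Conditionally on $F$, we apply Lemma~\ref{lemma:label} to the triple $(\pi_h,s_r,s_{r-1})$, where $r$ is uniform in $[h]$ and independent of $\pi_h$. We can take $\eta=1/h$, and the failure probability is at most $20\delta+8u/h=0.06$.

We now average over $T_1,\ldots,T_h$ and $F$ as well. There is a fixed value of $r$ for which the failure probability is at most $0.06$. We construct a locator for $\mu_r$ with $T=T_r$. The other sets are part of the randomness of this construction.

\medskip\noindent\emph{The locator.}
We take the coins and the image from Lemma~\ref{lemma:label}, and we replace every label $\pi_h$ by the length $|z_r|$ recorded in it.

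For every possible index $I$ of $T_r$, we draw a path $\pi^I$ from the distribution of $\pi_{r-1}$ given $I_r=I$. Let $P(I)$ be the string of $\pi^I$. For every possible exit $(I,z)$, we draw a path $\sigma(I,z)$ from the distribution of $\pi_h$ given $\pi_r=(\pi^I,I,z)$. Here ``possible'' means that the probability given $T_r$ is positive. For the remaining indices $P(I)$ is empty. Every string $R(I,z)$ has $B^{h-r}$ symbols and is defined as follows.
\begin{itemize}
\item If $I$ is possible and the node is inner, then $R(I,z)=F(\pi^I,I,z)$.
\item If the node is a possible exit, then $R(I,z)$ consists of the $B^{h-r}$ symbols of the key $x_{\sigma(I,z)}$ that follow its first $|P(I)|+(|z|-1)B^{h-r}$ symbols.
\item Otherwise $R(I,z)$ consists of new symbols.
\end{itemize}
In the second case, $R(I,z)$ is made of blocks of $F$ that belong to paths starting with $(\pi^I,I,z)$, followed by random symbols from the part of $x_{\sigma(I,z)}$ after its stem. Thus no random symbol is used twice in $R$. By Lemma~\ref{lemma:label}(a), given the sets and the chosen paths, all symbols of $R$ are uniform and independent of each other and of the coins. The query $q$ is not used in the construction. This gives (L1). Property (L2) follows from (\ref{eq:paths}) and Lemma~\ref{lemma:label}(b).

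Finally, let $q$ be drawn from $\mu_r$ given $T_r$, and let $(I,z)$ be its exit. Given $T_1,\ldots,T_h$ and $F$, the path $i=\sigma(I,z)$ has the same distribution as $\pi_h$, and it is independent of the construction of Lemma~\ref{lemma:label}. For this path,
\[
s_r=|P(I)|+|z|B^{h-r},\qquad s_{r-1}=|P(I)|+B^{h-r+1}.
\]
Hence $p(q)$ consists of $x_i[1..s_r]$ followed by $s_{r-1}-s_r$ new symbols. By the choice of $r$, it probes a cell with label $|z|$ with probability at least $0.94$. This gives (L3), and Lemma~\ref{lemma:locator} shows that $t=\Omega(\log B)$.
\end{proof}

\section*{Appendix A. Proof of Lemma~\ref{lemma:hard}}
We use the following theorem of P\v{a}tra\c{s}cu and Thorup. It was proved for deterministic queries in~\cite{PT06} and extended to randomized queries with constant error probability in~\cite{PT07}. Write $\lg x=\lceil\log(x+2)\rceil$. Consider static predecessor search among $n$ keys of $\lambda\le w$ bits with $S\ge n$ cells of $w$ bits, and let $\sigma=\lg(S/n)+\lg w$. Then the query time is at least a constant multiple of
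\[
\min\left\{\log_wn,\ \ \lg\frac{\lambda-\lg n}{\sigma},\ \
\frac{\lg\frac{\lambda}{\sigma}}{\lg\left(\frac{\sigma}{\lg n}\cdot\lg\frac{\lambda}{\sigma}\right)},\ \
\frac{\lg\frac{\lambda}{\sigma}}{\lg\left(\lg\frac{\lambda}{\sigma}\big/\lg\frac{\lg n}{\sigma}\right)}\right\}.
\]
We apply it with $\lambda=\log n+ga\le2\log n$ and $S=n2^{\Theta(a)}$, so that $\sigma=\Theta(a)$. The first term is at least $g$ and the second is $\Omega(\log g)$. Since $\lambda=\Theta(\log n)$, the denominators of the last two terms are $O(1)$, and their numerators are $\Omega(\log g)$. Hence the query time is $\Omega(\log g)$.

Suppose now that for every distribution on pairs $(T,q)$ with $q\notin T$ there is a deterministic data structure with $n2^{Ca}$ cells, at most $k$ probes, and error probability at most $1/3$. There are finitely many inputs and finitely many such data structures. By the minimax principle~\cite{Y77}, there is a distribution on these data structures that errs with probability at most $1/3$ on every such input.

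The shared randomness can be removed by sampling, as in~\cite{N91}. There are at most $2^{w(n+1)}$ inputs. By the Chernoff bound, there is a list of $O(nw)$ data structures such that at most a $0.35$ fraction of them err on any one input. For each $T$ we can then select $O(w)$ members of the list such that at most a $0.4$ fraction of them err on any one $q$. We store the selected structures, their positions in the list, and a dictionary for $T$.

A query first checks whether $q\in T$. If not, it takes the majority answer of a constant number of randomly chosen stored structures. This solves predecessor search with $n2^{O(a)}$ cells, $O(k+1)$ probes and an arbitrarily small constant error probability. Hence $k+1=\Omega(\log g)$. Since no data structure can solve the problem without probes, $k=\Omega(\log g)$, and the Lemma follows.

\end{document}
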